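\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bu}{\mathbf u}
\newcommand{\e}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{Fourier Decay of All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Polynomial Fourier decay of a measure $\mu$ says that $\mu$ can be replaced by its mollification at scale $\rho$ in every two-point correlation, at the cost of a power of $\rho$. We prove that for nonlinear conformal fractal measures the same holds for correlations of every order, including those of commuting flows and of polynomial actions of nilpotent groups. The result covers Patterson--Sullivan measures of Zariski dense convex cocompact groups, Gibbs measures of non-integrable conformal systems, and self-similar measures whose rotations have a spectral gap. The dimension of the measure may be arbitrarily small. Applications include multiple ergodic theorems along dilates of these measures, a multidimensional polynomial Szemer\'edi theorem with differences in every large dilate of the support, and arithmetic progressions of primes with differences in sparse fractal sets.
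\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and summary of main results}

A probability measure $\mu$ on $\R^d$ has \emph{polynomial Fourier decay} if
\[
\widehat\mu(\xi)=\int e^{2\pi i\langle \xi,t\rangle}\,d\mu(t)
\]
is $O(\|\xi\|^{-\kappa})$ for some $\kappa>0$. This is now known for many measures that arise from nonlinear dynamics; see \cite{BD,LNP,SS,BS,ARW}. Baker, Khalil and Sahlsten \cite{BKS} gave a common proof in all dimensions, based on Khalil's $L^2$-flattening theorem \cite{Kh}.

Fourier decay is a form of pseudorandomness. Fix a smooth even probability density $\psi$ supported in the unit ball, and put $\psi_\rho=\rho^{-d}\psi(\cdot/\rho)$. By the spectral theorem, polynomial decay gives
\begin{equation}\label{eq:multi}
\Big\|\int T_1^tf_1\cdots T_k^tf_k\;d(\mu-\mu*\psi_\rho)(t)\Big\|_{L^2}\ll\rho^{\kappa}
\end{equation}
when $k=1$, uniformly over all measure preserving $\R^d$-flows and all functions bounded by $1$. The converse also holds. For $k\ge2$ commuting flows, \eqref{eq:multi} governs arithmetic progressions and corners whose side is sampled from $\mu$, and Fourier decay does not imply it. The standard counterexample is the sphere \cite{Bo}, which has optimal decay but on which $e^{iR\|t\|^2}$ is constant.

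We prove \eqref{eq:multi} for every $k$ for the conformal measures of \cite{BKS}. It is convenient to work with a single class of test functions that contains all the usual multiple correlations.

\begin{definition}\label{def:order}
Let $\cC_0$ be the set of constant functions on $\R^d$ of modulus at most $1$. For $k\ge1$, a continuous map $F$ from $\R^d$ to the closed unit ball of a Hilbert space has \emph{order at most $k$} if
\[
t\mapsto\langle F(t+h),F(t)\rangle\quad\text{belongs to }\cC_{k-1}\text{ for every }h\in\R^d.
\]
Let $\cC_k$ be the set of functions $t\mapsto\langle F(t),v\rangle$ with $F$ of order at most $k$ and $\|v\|\le1$. For a finite signed measure $\sigma$ put $\|\sigma\|_{(k)}=\sup_{c\in\cC_k}|\int c\,d\sigma|$. We say that $\mu$ has \emph{Fourier decay of all orders} if there is $\theta>0$ such that
\[
\|\mu-\mu*\psi_\rho\|_{(k)}\ll_k\rho^{\theta^k}\qquad\text{for all }k\ge1\text{ and }0<\rho\le1.
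\]
\end{definition}

A map of order $1$ is an orbit of a unitary representation, so $\|\sigma\|_{(1)}=\|\widehat\sigma\|_\infty$. The case $k=1$ is therefore ordinary polynomial decay. The class $\cC_k$ contains $e^{iP}$ for every real polynomial $P$ of degree $k$, and the integrand in \eqref{eq:multi} has order at most $k$.

We establish Fourier decay of all orders for the following measures.
\begin{enumerate}
\item \textbf{Gibbs measures for non-integrable conformal systems}: Theorem~\ref{thm:gibbs}.
\item \textbf{Patterson--Sullivan measures} of Zariski dense convex cocompact groups: Theorem~\ref{thm:PS}.
\item \textbf{Self-similar measures} whose rotations have a spectral gap: Theorem~\ref{thm:selfsim}.
\end{enumerate}
No lower bound on the dimension is assumed. We know of no published estimate of the form \eqref{eq:multi} that holds for all $k$ for a singular measure in any of these classes.

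Carnovale \cite{Ca} introduced a different higher order notion of Fourier decay, based on the Gowers norms of $\mu$ itself. That notion is confined to large sets, since already $\widehat\mu\in L^4$ forces the support to have dimension at least $d/2$. For Cantor sets of integers defined by missing digits, Burgin, Fragkos, Lacey, Mena and Reguera \cite{BFLMR} recently proved a Szemer\'edi theorem. Those sets are iterated sumsets, whereas nonlinear fractals have no such exact additive structure.

\subsection{Discussion of the method}

The proof has three steps.

\medskip\noindent\textbf{Step 1. A finite-state model.} Up to an error $\e$, the small pieces of $\mu$ have only $\e^{-O(1)}$ shapes, which we call states. We choose $k$ scales and approximate $\mu$ by a $k$-fold convolution in which each factor depends on the state before it and the state after it.

\medskip\noindent\textbf{Step 2. Flattening and separation.} Each factor has a small Fourier transform at the relevant frequencies, even after we condition on the state at which it ends. Here we adapt the scheme of \cite{BKS}. The conditioning is harmless because the flattening bound passes to smaller measures.

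\medskip\noindent\textbf{Step 3. Descent.} One application of the Cauchy--Schwarz inequality removes the finest factor and lowers the order by one. Summing over states costs a power of the precision, and the next scale is chosen so that its gain is larger.

\medskip
Step 3 is modeled on Viola's proof \cite{Vi} that a sum of $k$ small-bias distributions fools polynomials of degree $k$. In that proof the summands are independent and each of them is spread over the whole group. Ours are dependent and live at widely separated scales. We deal with this by putting the cancellation into a signed finest factor and carrying the state through the induction. No inverse theorem for Gowers norms is used, which is why the bounds are polynomial and why commuting flows cause no extra difficulty. The outcome is a general criterion, Theorem~\ref{thm:criterion}.

\subsection{Gibbs measures for conformal systems}

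We use the setting of \cite[Theorem 1.12]{BKS}. Let $\{f_a\}$ be a finite family of $C^2$ conformal contractions of $[0,1]^d$ with the strong separation condition, and fix a topologically mixing subshift of finite type. Let $X\subset\R^d$ be the image of the subshift and $X_\ba$ the image of the cylinder of an admissible word $\ba$. We write $\ba\leadsto x$ if $\ba$ may precede the coding of $x$; this relation extends to a small neighborhood $U$ of the attractor. Let $\phi\in C^1(U)$ have pressure zero, and put
\[
w_\ba(x)=\exp\sum_{i=1}^{n}\phi(f_{a_i}\circ\cdots\circ f_{a_n}x),\qquad
\mathcal L_{\tau}h(x)=\sum_{a\leadsto x}w_a(x)\|D_xf_a\|^{i\tau}h(f_ax).
\]
The \emph{Gibbs measure} is the probability measure with $\mathcal L_0^*\mu=\mu$. It is shift invariant when $\phi$ is normalized. We make two assumptions. First, there is $\varrho<1$ such that for all large $|\tau|$ and all $n$,
\begin{equation}\label{eq:gap}
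\|\mathcal L_\tau^nh\|_\infty\ll\varrho^n|\tau|\big(\|h\|_\infty+|\tau|^{-1}\|Dh\|_\infty\big).
\end{equation}
This follows from the uniform non-integrability (UNI) condition, by \cite[Proposition 1.14]{BKS}. Second, $\mu$ is \emph{uniformly affinely non-concentrated}: there are $C,\alpha>0$ such that
\begin{equation}\label{eq:nonconc}
\mu(W^{(\e r)}\cap B(x,r))\le C\e^\alpha\mu(B(x,r))
\end{equation}
for all $x\in\supp\mu$, $0<r,\e\le1$ and all affine hyperplanes $W$. Here $W^{(s)}$ is the $s$-neighborhood of $W$. For $d=1$ this holds automatically.

\begin{thm}\label{thm:gibbs}
A Gibbs measure that satisfies \eqref{eq:gap} and \eqref{eq:nonconc} has Fourier decay of all orders.
\end{thm}

An example is the normalized Hausdorff measure on the set $E_D$ of numbers whose continued fraction digits lie in a finite set $D$ with at least two elements. The dimension of $E_D$ can be arbitrarily small.

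\subsection{Patterson--Sullivan measures}

Let $\Gamma$ be a discrete, Zariski dense, convex cocompact group of orientation preserving isometries of $\mathbb H^{d+1}$, $d\ge1$. We use the upper half-space model and assume that the limit set $\Lambda$ is contained in $\R^d$.

\begin{thm}\label{thm:PS}
The Patterson--Sullivan measure of $\Gamma$ has Fourier decay of all orders.
\end{thm}

The case $k=1$ is due to Bourgain and Dyatlov \cite{BD} for $d=1$, to Li, Naud and Pan \cite{LNP} for Schottky groups with $d=2$, and to \cite{BKS} in general. Our proof uses that case as an input.

\subsection{Self-similar systems}

Let $f_a(x)=r_aO_ax+t_a$ be finitely many contracting similarities of $\R^d$, $d\ge3$, with $r_a>0$, $O_a\in\mathrm{SO}(d)$ and no common fixed point. Let $\mu=\sum_ap_af_a\mu$ with all $p_a>0$. No separation condition is imposed.

\begin{thm}\label{thm:selfsim}
Suppose that $Pu(e)=\sum_ap_au(O_a^Te)$ has spectral radius less than $1$ on the functions of mean zero in $L^2(\mathbb S^{d-1})$. Then $\mu$ has Fourier decay of all orders.
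\end{thm}

For $d\neq4$ the hypothesis holds when the $O_a$ have algebraic entries and generate a dense subgroup \cite{BdS}.

\subsection{Applications}

In this subsection $\mu$ is any probability measure from Theorems~\ref{thm:gibbs}--\ref{thm:selfsim}.

\subsubsection{Multiple ergodic averages}
Let $G$ be a nilpotent Lie group with a filtration of finite length. Suppose that $G$ acts on a probability space by measure preserving maps, with strongly continuous Koopman representation $U$. Given continuous polynomial maps $g_1,\dots,g_\ell:\R^d\to G$ and functions $f_j$ bounded by $1$, put
\begin{equation}\label{eq:F}
F(t)=\prod_{j=1}^\ell U_{g_j(t)}f_j\in L^2.
\end{equation}

\begin{cor}\label{cor:ergodic}
The bound \eqref{eq:multi} holds for all $k$ and all commuting flows, with $\kappa=\theta^k$. For $F$ as in \eqref{eq:F},
\[
\Big\|\int F\,d(\mu-\mu*\psi_\rho)\Big\|_{L^2}\le C\rho^\kappa,
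\]
where $C$ and $\kappa>0$ depend only on $\mu$, $\psi$, $\ell$ and the length of the filtration. Moreover,
\[
\lim_{r\to\infty}\int F(rt)\,d\mu(t)=\lim_{r\to\infty}\int_{[0,1]^d}F(rt)\,dt\qquad\text{in }L^2.
\]
\end{cor}

The limit on the right exists by the work of Walsh \cite{Wa} and Zorin-Kranich \cite{ZK}. For a single linear flow, the convergence is the known consequence of $\widehat\mu(\xi)\to0$; see \cite{Bj}.

\subsubsection{Patterns at all large scales}
Bourgain \cite{Bo} showed that a subset of $\R^d$ of positive density need not contain three-term progressions with differences on every large sphere. Cook, Magyar and Pramanik \cite{CMP} recovered such a statement for $\ell^p$-spheres in high dimensions, and Durcik, Kova\v c and Rimani\'c \cite{DKR} extended it to corners. For our fractals there is no restriction on the pattern.

\begin{cor}\label{cor:szem}
Let $P_1,\dots,P_\ell:\R^d\to\R^n$ be polynomial maps that vanish at $0$, and let $E\subset\R^n$ be measurable with positive upper Banach density. For every sufficiently large $r$ there are $x\in E$ and a nonzero $t\in r\cdot\supp\mu$ with $x+P_j(t)\in E$ for all $j$.
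\end{cor}

\subsubsection{Progressions of primes}
Since the error in \eqref{eq:multi} is a power, it survives logarithmic losses.

\begin{cor}\label{cor:primes}
Let $d=1$, $\supp\mu\subset(0,\infty)$ and $k\ge3$. For every large $N$ there is an integer $h$ within distance $1$ of $N\cdot\supp\mu$ such that $n,n+h,\dots,n+(k-1)h$ are all prime for $\gg N/(\log N)^k$ values of $n\le2N$.
\end{cor}

When $\supp\mu=E_D$ there are only $O(N^{\dim E_D})$ candidates for $h$.

\subsection{Generalizations and future directions}

We do not improve the known exponents for $k=1$. We also do not treat the other two families in \cite{BKS}. For its Diophantine self-similar measures, conditioning on the state can leave a lattice, so Step 2 fails. For its non-conformal measures, the separation estimate holds only for most random fibers, and our criterion would need an averaged form. Finally, we do not know whether the spectral gap can be removed from Theorem~\ref{thm:selfsim}, even for $k=1$.

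\subsection{Organisation of the article}
Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:criterion} proves the general criterion. Sections~\ref{sec:gibbs}, \ref{sec:PS} and \ref{sec:selfsim} verify it for the three classes of measures and do not depend on one another. Section~\ref{sec:appl} proves the corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $A\ll B$ for $A\le CB$, and $A\asymp B$ if also $B\ll A$. The total variation of a measure is $|\sigma|$, and $x+A\sigma$ is the image of $\sigma$ under $t\mapsto x+At$. In particular, $r\sigma$ denotes a dilate of $\sigma$ when $r$ is a scale. Weights are always written in front of a bracket. From now on a \emph{similarity} is a linear map of the form $\|A\|O$ with $O\in\mathrm O(d)$. Put
\[
d_r(\sigma,\sigma')=\sup\Big\{\Big|\int\varphi\,d(\sigma-\sigma')\Big|:\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1/r\Big\}.
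\]
For a similarity $A$ and $r'\le r$ we have
\begin{equation}\label{eq:dist}
d_{r'}\le\frac r{r'}\,d_r,\qquad d_{\|A\|r}(x+A\sigma,x+A\sigma')=d_r(\sigma,\sigma'),\qquad|(\sigma-\sigma')*\psi_r|\ll d_r(\sigma,\sigma').
\end{equation}

\subsection{Correlation functions}
By induction on $k$, we have $\cC_{k-1}\subset\cC_k$, and $\cC_k$ is invariant under affine changes of variable. Hence
\[
\|\sigma*\sigma'\|_{(k)}\le|\sigma'|\,\|\sigma\|_{(k)},\qquad\Big\|\int F\,d\sigma\Big\|\le\|\sigma\|_{(k)}\quad\text{for $F$ of order at most }k.
\]

Let $G=G_0\ge G_1\ge\dots\ge G_{L+1}=\{1\}$ with $[G_i,G_j]\subset G_{i+j}$. Put $\cG_{L+1}=\{1\}$. For $i\le L$, let $\cG_i$ be the set of maps $g:\R^d\to G_i$ whose derivatives $D_hg(t)=g(t)^{-1}g(t+h)$ all lie in $\cG_{i+1}$. The \emph{polynomial maps} are the elements of $\cG_0$. Each $\cG_i$ is a normal subgroup of $\cG_0$ under pointwise multiplication \cite[Section 4]{ZK}.

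\begin{lem}\label{lem:PET}
For commuting flows, $\prod_{j\le k}T_j^tf_j$ has order at most $k$. The map \eqref{eq:F} has order at most a constant depending only on $\ell$ and $L$.
\end{lem}

\begin{proof}
In the first case put $f_j'=T_j^hf_j\cdot\overline{f_j}$. Then
\[
\langle F(t+h),F(t)\rangle=\Big\langle\prod_{j<k}T_j^tT_k^{-t}f_j',\ \overline{f_k'}\Big\rangle,
\]
and we induct on $k$.

The second case is Bergelson's PET induction \cite{Be,BL}. Changing the $f_j$, we may assume that $g_j(0)=1$. We first suppose that no $g_j$ is trivial. The \emph{level} of $g$ is the largest $i$ with $g\in\cG_i$. Let $w_i$ be the number of cosets of $\cG_{i+1}$ that contain some $g_j$ of level $i$, and order the vectors $w=(w_0,\dots,w_L)$ lexicographically.

If $g$ has level $i$ and $g(0)=1$, then $g(h)=D_hg(0)\in G_{i+1}$. So $g^{h}(t)=g(t+h)g(h)^{-1}$ lies in $g\,\cG_{i+1}$. Let $g_*$ be one of the $g_j$ of largest level $i_*$. Applying $U_{g_*(t)}^{-1}$ inside the inner product gives $\langle F(t+h),F(t)\rangle=\langle F'(t),v\rangle$. Here $F'$ has the form \eqref{eq:F} for the nontrivial maps among $g_*^{-1}g_j$ and $g_*^{-1}g_j^h$, and $v$ collects the factors attached to trivial maps.

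For the new system, $w_i$ is unchanged when $i<i_*$, and $w_{i_*}$ is smaller by one. The new system has at most $2\ell$ members, so there are finitely many possibilities for its vector. Induction on the well-ordered set of vectors bounds the order in terms of $w$ and $\ell$. Finally, a trivial $g_j$ can be accommodated at the cost of one more step: take $g_*=1$, and the same computation gives a system of at most $2\ell$ nontrivial maps.
\end{proof}

The next lemma is what allows us to lower the order.

\begin{lem}\label{lem:CS}
Let $F$ have order at most $k\ge1$, let $\sigma$ be a signed measure supported in $B(0,R)$, and put
\[
\Phi(t)=\Big\|\int F(t+u)\,d\sigma(u)\Big\|^2.
\]
\begin{enumerate}
\item For every finite signed measure $\nu$, we have $|\int\Phi\,d\nu|\le|\sigma|^2\|\nu\|_{(k-1)}$.
\item For every $r>0$, we have $\Phi*\psi_r\ll(1+R/r)^d\|\widehat\sigma\|_\infty^2$ everywhere.
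\item We have $|\Phi(t+h)-\Phi(t)|\le2|\sigma|\,|\sigma*\delta_h-\sigma|$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Phi(t)=\iint\langle F(t+u),F(t+u')\rangle\,d\sigma(u)\,d\sigma(u')$. For fixed $u,u'$ the integrand is a translate of an element of $\cC_{k-1}$, which gives (1). On a ball $B(t_0,r)$, the function $\Phi$ does not change if we set $F=0$ outside $B(t_0,R+r)$. Plancherel's theorem for Hilbert space valued functions then gives
\[
\int_{B(t_0,r)}\Phi\le\|\widehat\sigma\|_\infty^2\operatorname{vol}B(t_0,R+r),
\]
which proves (2). Part (3) follows from $\|F\|\le1$.
\end{proof}

\subsection{Flattening}
For a positive measure $\omega$ and an integer $m\ge1$, put
\[
J_m(\omega,T)=\int|\widehat\omega(\xi)|^{2m}e^{-\pi\|\xi\|^2/T^2}d\xi
=T^d\int e^{-\pi T^2\|y_1+\dots+y_m-y_{m+1}-\dots-y_{2m}\|^2}d\omega^{\otimes2m}(y).
\]

\begin{lem}\label{lem:J}
Let $T\ge1$.
\begin{enumerate}
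\item If $\omega'\le\omega$ and $T'\ge T$, then $J_m(\omega',T')\le(T'/T)^dJ_m(\omega,T)$.
\item If $\omega$ is obtained from $\omega'$ by moving mass through distances at most $K/T$, then $J_m(\omega,T)\ll_{m,K}J_m(\omega',T)$.
\item If $\omega$ has bounded mass and support and $0<\lambda\le1$, then $\{\|\zeta\|\le T:|\widehat\omega(\zeta)|>\lambda\}$ is covered by $O_m(\lambda^{-2m-d}J_m(\omega,T))$ unit balls.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate from the second formula for $J_m$. If $\|Y-Y'\|\le2mK/T$, then $e^{-\pi T^2\|Y\|^2}\ll e^{-\pi T^2\|Y'\|^2/4}$. Hence $J_m(\omega,T)\ll J_m(\omega',T/2)\le J_m(\omega',T)$, which is (2). For (3), take a maximal $1$-separated subset of the set in question. Since $\widehat\omega$ is Lipschitz, $|\widehat\omega|\ge\lambda/2$ on disjoint balls of radius $\asymp\lambda$ around its points.
\end{proof}

We use Khalil's theorem in the following form \cite[Corollary 11.5]{Kh}, \cite[Theorem 1.3]{BKS}. If a compactly supported probability measure $\nu$ satisfies \eqref{eq:nonconc}, then for each $\e>0$ there is $\tau>0$ such that $\{\|\xi\|\le T:|\widehat\nu(\xi)|>T^{-\tau}\}$ is covered by $O_\e(T^\e)$ unit balls. The constants depend only on $\e$, on the constants in \eqref{eq:nonconc} and on the diameter of the support. Taking $2m\tau\ge d$ and summing over dyadic annuli, we obtain:
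\begin{equation}\label{eq:flat}
\text{for every }\e>0\text{ there is }m\text{ such that }J_m(\nu,T)\ll_\e T^\e\text{ for all }T\ge1.
\end{equation}

\section{A criterion for decay of all orders}\label{sec:criterion}

\subsection{Statement of the criterion}

\begin{definition}\label{def:adm}
Let $\cF$ be an $\mathrm O(d)$-invariant family of positive measures on $\R^d$ with uniformly bounded masses and supports. We call $\cF$ \emph{admissible} if there are $D\ge1$ and $\kappa_0\in(0,1)$ such that the following hold for all sufficiently small $r$. All constants are required to be uniform over $\cF$, and all sums are finite with nonnegative weights.
\begin{itemize}
\item[(C)] \emph{Complexity.} The family $\cF$ contains an $r$-net for $d_1$ with at most $r^{-D}$ elements.

\item[(F)] \emph{Flattening.} For every $\nu\in\cF$ there are weights $c_l$, points $y_l$ and measures $\nu_l\in\cF$ with
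\[
d_r\Big(\nu,\sum_lc_l\,[y_l+r\nu_l]\Big)\ll r.
\]
The measure $\omega=\sum_lc_l\delta_{y_l}$ has bounded mass and support. For every $\e>0$ there is $m=m(\e)$ with $J_m(\omega,1/r)\ll_\e r^{-\e}$.

\item[(S)] \emph{Separation.} For every $\mu\in\cF$ there are weights $c_i,p_{ij}$, bounded points $x_{ij}$, measures $\nu_i\in\cF$ and similarities $A_{ij}$ with $r^{11/10}\le\|A_{ij}\|\le r$ such that
\[
d_r\Big(\mu,\sum_{i,j}c_ip_{ij}\,[x_{ij}+A_{ij}\nu_i]\Big)\ll r,\qquad\sum_ic_i\ll1,\qquad\sum_jp_{ij}\ll1.
\]
For every unit vector $e$,
\begin{equation}\label{eq:sep}
\sum_ic_i\ \sup_{v\in\R^d}\ \sum_{j:\ \|A_{ij}^Te-v\|\le r^{6/5}}p_{ij}\ \ll\ r^{\kappa_0}.
\end{equation}
\end{itemize}
\end{definition}

The point of (S) is that $\nu_i$ does not depend on $j$. The same small piece occurs in $\mu$ with many different linear parts.

\begin{thm}\label{thm:criterion}
Every member of an admissible family has Fourier decay of all orders, with uniform constants.
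\end{thm}

For the rest of this section $\cF$ is admissible. Implied constants may depend on $\cF$, $\psi$ and $k$.

\subsection{Decay conditioned on the next state}

\begin{prop}\label{prop:step}
There are $\kappa,\theta_0\in(0,1/10)$ with the following property. Let $q$ be small, let $q^{\theta_0}\le\e\le1/2$, and let $\cS\subset\cF$ be a finite $\e$-net. For every $\mu\in\cF$ there are positive measures $\tau_s$, $s\in\cS$, supported in a fixed ball and with $\sum_s|\tau_s|\ll1$, such that
\begin{align}
d_q\Big(\mu,\sum_{s\in\cS}\tau_s*(qs)\Big)&\ll\e,\label{eq:step1}\\
|\widehat{\tau_s}(\xi)|&\ll q^\kappa\qquad\text{for all }s\text{ and }q^{-1+\kappa}\le\|\xi\|\le q^{-1-\kappa}.\label{eq:step2}
\end{align}
\end{prop}

\begin{proof}
Let $m=m(\kappa_0/4)$ be given by (F), and put
\[
\kappa=\frac{\kappa_0}{24(m+d)},\qquad\theta_0=\frac{\kappa_0}{12d^2},\qquad r=q^{2/3}.
\]
Apply (S) at scale $r$. By \eqref{eq:dist}, the error in the metric $d_q$ is $O(r^{1/2})$.

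Choose a finite set $\mathcal R$ of similarities with norms in $[r^{11/10},r]$ such that each $A_{ij}$ has a neighbor $A_{ij}^*\in\mathcal R$ with $\|A_{ij}-A_{ij}^*\|\le\e\|A_{ij}^*\|$. We can arrange that
\[
\#\mathcal R\ll\e^{-d^2}\log(1/r)\ll r^{-\kappa_0/4}.
\]

Fix $i$ and $A^*\in\mathcal R$. Put $b=q/\|A^*\|$, so that $r^{1/2}\le b\le r^{2/5}$. Apply (F) to $\nu_i$ at scale $b$, obtaining $c_l,y_l,\nu_l$ and $\omega$. We have $bA^*\nu_l=qO\nu_l$ for an orthogonal matrix $O$, and $O\nu_l\in\cF$. Choose $s(l)\in\cS$ within $\e$ of $O\nu_l$, and define
\[
\omega_{i,A^*,s}=\sum_{l:\ s(l)=s}c_l\delta_{y_l}\le\omega.
\]
If $A_{ij}^*=A^*$, then $\|A_{ij}\|b\asymp q$ and $d_q(bA_{ij}\nu_l,qs(l))\ll\e$. Therefore
\[
d_q\Big(A_{ij}\nu_i,\ \sum_s(A_{ij}\omega_{i,A^*,s})*(qs)\Big)\ll b+\e.
\]
Since $r^{1/2}\le b\le q^{4/15}\le\e$, the bound \eqref{eq:step1} holds for
\[
\tau_s=\sum_{i,j}c_ip_{ij}\,[x_{ij}+A_{ij}\omega_{i,A_{ij}^*,s}].
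\]

Now fix $s$, and fix $\xi$ as in \eqref{eq:step2}. If $A_{ij}^*=A^*$, then $\|A_{ij}^T\xi\|\le T:=2q^{-\kappa}/b$. By Lemma~\ref{lem:J}(1) and (F),
\[
J_m(\omega_{i,A^*,s},T)\ll q^{-d\kappa}b^{-\kappa_0/4}\le q^{-d\kappa}r^{-\kappa_0/8}.
\]
By Lemma~\ref{lem:J}(3), we have $|\widehat{\omega}_{i,A^*,s}|\le q^\kappa$ on $B(0,T)$ outside a union of
\[
O\big(q^{-(2m+2d)\kappa}r^{-\kappa_0/8}\big)=O(r^{-\kappa_0/4})
\]
unit balls. These balls depend on $i$, $A^*$ and $s$, but not on $j$.

Put $e=\xi/\|\xi\|$. If $A_{ij}^T\xi$ lies in a given unit ball, then $A_{ij}^Te$ lies in a given ball of radius $1/\|\xi\|\le q^{1-\kappa}\le r^{6/5}$. Summing over $A^*$ and over the exceptional balls, and using \eqref{eq:sep}, we find
\[
|\widehat{\tau_s}(\xi)|\le\sum_{i,j}c_ip_{ij}\big|\widehat\omega_{i,A_{ij}^*,s}(A_{ij}^T\xi)\big|
\ll q^\kappa+\#\mathcal R\cdot r^{-\kappa_0/4}\,r^{\kappa_0}\ll q^\kappa.\qedhere
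\]
\end{proof}

\subsection{The finite-state model}

Put
\[
\vartheta=\min\Big\{\frac{\theta_0}{3},\ \frac{\kappa}{3D+6}\Big\}.
\]
This number does not depend on $k$. Fix $k\ge1$, $\mu\in\cF$ and a small $\rho$. Define $q_0,\dots,q_{k+1}$ and $r_0,\dots,r_k$ by
\[
q_{j+1}=q_j^\vartheta,\qquad r_0=1,\qquad r_j=q_1\cdots q_j,\qquad r_k=\rho.
\]
Since $\vartheta\le1/2$, we have
\begin{equation}\label{eq:scales}
r_j/\rho\le q_{j+1}^{-2},\qquad q_{k+1}\le\rho^{\vartheta^k/2}.
\end{equation}
In particular all the $q_j$ are small when $\rho$ is small in terms of $k$.

Let $\cS_0=\{\mu\}$. For $1\le j\le k$, let $\cS_j\subset\cF$ be a $q_{j+1}^3$-net with $\#\cS_j\le q_{j+1}^{-3D}$. For each $s'\in\cS_{j-1}$, apply Proposition~\ref{prop:step} to $s'$ with $q=q_j$, $\e=q_{j+1}^3$ and $\cS=\cS_j$. Call the resulting measures $\tau_{s',s}$. Define
\[
\nu_{0,\mu}=\delta_0,\qquad\nu_{j,s}=\sum_{s'\in\cS_{j-1}}\nu_{j-1,s'}*(r_{j-1}\tau_{s',s}),\qquad\mu_j=\sum_{s\in\cS_j}\nu_{j,s}*(r_js).
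\]
Then $\mu_0=\mu$ and $\sum_s|\nu_{j,s}|\ll1$. By \eqref{eq:step1} and \eqref{eq:dist}, we have $d_{r_j}(\mu_{j-1},\mu_j)\ll q_{j+1}^3$. Using \eqref{eq:scales}, we conclude that
\begin{equation}\label{eq:model}
d_\rho(\mu,\mu_k)\ll\sum_{j=1}^k\frac{r_j}{\rho}\,q_{j+1}^3\ll q_{k+1}.
\end{equation}

\subsection{Descent}

\begin{prop}\label{prop:descent}
For $0\le j\le k$, $s\in\cS_j$ and $r_jq_{j+1}^3\le a\le a'\le2r_j$, we have
\[
\|\nu_{j,s}*(\psi_a-\psi_{a'})\|_{(j)}\ll q_j^\kappa.
\]
\end{prop}

\begin{proof}
For $j=0$ the left side vanishes, since the measure has total mass zero. Let $j\ge1$ and assume the statement for $j-1$. Write $q=q_j$ and
\[
\nu_{j,s}*(\psi_a-\psi_{a'})=\sum_{s'\in\cS_{j-1}}\nu_{j-1,s'}*\sigma_{s'},\qquad\sigma_{s'}=(r_{j-1}\tau_{s',s})*(\psi_a-\psi_{a'}).
\]
The measure $\sigma_{s'}$ is supported in a ball of radius $O(r_{j-1})$ about $0$. It satisfies $|\sigma_{s'}|\ll1$ and $|\sigma_{s'}*\delta_h-\sigma_{s'}|\ll\|h\|/a$. We claim that
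\begin{equation}\label{eq:sigma}
\|\widehat{\sigma_{s'}}\|_\infty\ll q^\kappa.
\end{equation}
If $\|\xi\|\le q^\kappa/r_j$, then $|\widehat\psi(a\xi)-\widehat\psi(a'\xi)|\ll a'\|\xi\|\ll q^\kappa$. If $\|\xi\|\ge q^{-\kappa}/r_j$, then $a\|\xi\|\ge q^{3\vartheta-\kappa}\ge q^{-\kappa/2}$, and both $\widehat\psi(a\xi)$ and $\widehat\psi(a'\xi)$ are $O(q^\kappa)$. In the remaining range, $r_{j-1}\|\xi\|$ lies between $q^{-1+\kappa}$ and $q^{-1-\kappa}$, so \eqref{eq:step2} applies. This proves \eqref{eq:sigma}.

Let $c=\langle F,v\rangle\in\cC_j$, and put $\Phi_{s'}(t)=\|\int F(t+u)\,d\sigma_{s'}(u)\|^2$. The measures $\nu_{j-1,s'}$ are positive and have bounded total mass. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big|\sum_{s'}\int c\,d(\nu_{j-1,s'}*\sigma_{s'})\Big|^2\ll\sum_{s'}\int\Phi_{s'}\,d\nu_{j-1,s'}.
\end{equation}
We estimate the right side in three moves.

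First replace each $\nu_{j-1,s'}$ by $\nu_{j-1,s'}*\psi_{a_0}$, where $a_0=r_{j-1}q^3$. By Lemma~\ref{lem:CS}(3), the total error is $O(a_0/a)=O(q^{2-3\vartheta})=O(q)$.

Next replace $\psi_{a_0}$ by $\psi_{r_{j-1}}$. By Lemma~\ref{lem:CS}(1) and the induction hypothesis, the total error is
\[
O\big(\#\cS_{j-1}\cdot q_{j-1}^\kappa\big)=O\big(q^{\kappa/\vartheta-3D}\big)=O(q).
\]

Finally, Lemma~\ref{lem:CS}(2) and \eqref{eq:sigma} give $\Phi_{s'}*\psi_{r_{j-1}}\ll q^{2\kappa}$ everywhere. Hence \eqref{eq:CS} is $O(q^{2\kappa}+q)=O(q^{2\kappa})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
Apply Proposition~\ref{prop:descent} with $j=k$, $a=\rho$ and $a'=2\rho$. Together with \eqref{eq:model}, \eqref{eq:dist} and \eqref{eq:scales}, it gives
\[
\|\mu*(\psi_\rho-\psi_{2\rho})\|_{(k)}\ll q_{k+1}+\#\cS_k\cdot q_k^\kappa\ll q_{k+1}+q_{k+1}^{\kappa/\vartheta-3D}\ll\rho^{\vartheta^k/2}.
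\]
This was proved for small $\rho$, and it is trivial for the remaining $\rho\le1$. The elements of $\cC_k$ are continuous, so $\int c\,d(\mu*\psi_{\rho'})\to\int c\,d\mu$ as $\rho'\to0$. Summing over the scales $2^{-n}\rho$ proves the theorem with $\theta=\vartheta/2$.\qed

\section{Self-conformal measures: Proof of Theorem~\ref{thm:gibbs}}\label{sec:gibbs}

For an admissible word $\bc$, possibly empty, put $\ell_\bc=\sup\|Df_\bc\|$, choose $x_\bc\in X_\bc$, and let $\mu_\bc$ be the normalized restriction of $\mu$ to $X_\bc$. We use the standard distortion estimates, collected in \cite[Section 2.1 and Appendix C]{BKS}:
\[
\|D_xf_\bc\|\asymp\ell_\bc,\qquad\|D_xf_\bc-D_yf_\bc\|\ll\ell_\bc\|x-y\|,\qquad w_\bc(x)\asymp\mu(X_\bc).
\]
The function $\log w_\bc$ is Lipschitz, uniformly in $\bc$, on the set where $\bc\leadsto x$. The identity $\mathcal L_0^*\mu=\mu$ gives
\begin{equation}\label{eq:inv}
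\mu|_{X_{\bc\bb}}=(f_\bc)_*(w_\bc\,\mu|_{X_\bb})
\end{equation}
whenever $\bc\bb$ is admissible and $\bb$ is nonempty. Choose $C_1$ such that $\ell_\bc\le C_1\ell_{\bc a}$ for all admissible $\bc a$, and put
\[
\cF=\big\{t^{-1}O(\mu_\bc-x_\bc):\ O\in\mathrm O(d),\ \ell_\bc\le t\le C_1\ell_\bc\big\}.
\]
This family contains a translate of $\mu$, so it suffices to show that it is admissible. Fix a member with data $\bc,t,O$. Rotating a decomposition preserves (F) and (S), so in those two parts we take $O$ to be the identity.

\subsection{Complexity}
Write $\bc=\bc'\bu$, where $\bu$ is the shortest suffix with $\ell_\bu\le r$, or $\bu=\bc$ if there is no such suffix. In the first case, $w_{\bc'}$ is constant on $X_\bu$ up to a factor $1+O(r)$, and $f_{\bc'}$ is affine there up to an error $O(r\ell_\bc)$. So in both cases \eqref{eq:inv} shows that our member is within $O(r)$ of
\[
y+L\,\ell_\bu^{-1}(\mu_\bu-x_\bu)
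\]
for a bounded vector $y$ and a bounded matrix $L$. The word $\bu$ has length $O(\log(1/r))$. After rounding $y$ and $L$ to precision $r$, only $r^{-O(1)}$ possibilities remain. This proves (C).

\subsection{Flattening}
Split $X_\bc$ into the maximal cylinders $X_{\bc\bu}$ with $\ell_{\bc\bu}\le tr$. This writes our member $\nu$ exactly as
\[
\nu=\sum_\bu\mu_\bc(X_{\bc\bu})\,[y_\bu+r\nu_\bu],\qquad y_\bu=\frac{x_{\bc\bu}-x_\bc}{t},\qquad\nu_\bu=\frac{1}{tr}(\mu_{\bc\bu}-x_{\bc\bu})\in\cF.
\]
The corresponding measure $\omega$ is obtained from $\nu$ by moving mass through distances $O(r)$. The members of $\cF$ satisfy \eqref{eq:nonconc} with uniform constants \cite[Proposition 5.2]{BKS}. So (F) follows from \eqref{eq:flat} and Lemma~\ref{lem:J}(2).

\subsection{Separation}
Let $n=\lfloor c_0\log(1/r)\rfloor$, where $c_0>0$ is so small that $\ell_\ba\ge r^{1/20}$ for all words $\ba$ of length $n$. Let $\bb$ run over the maximal cylinders with $\ell_\bb\le r$, and put $\nu_\bb=r^{-1}(\mu_\bb-x_\bb)\in\cF$. By \eqref{eq:inv},
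\[
\mu_\bc=\frac1{\mu(X_\bc)}\sum_{\bb}\sum_{\ba}(f_{\bc\ba})_*(w_{\bc\ba}\,\mu|_{X_\bb}),
\]
where $\ba$ has length $n$ and $\bc\ba\bb$ is admissible. On $X_\bb$, replace $w_{\bc\ba}$ by its value at $x_\bb$ and $f_{\bc\ba}$ by its affine approximation at $x_\bb$. The first change costs $O(r)$ in total variation. After rescaling by $t^{-1}$, the second moves points by $O(r^2)$. We obtain a decomposition as in (S), with
\[
c_\bb=\mu(X_\bb),\qquad p_{\bb\ba}=\frac{w_{\bc\ba}(x_\bb)}{\mu(X_\bc)}\ll w_\ba(x_\bb),\qquad A_{\bb\ba}=\frac rt\,D_{x_\bb}f_{\bc\ba}.
\]
For small $r$ we have $r^{11/10}\le\|A_{\bb\ba}\|\le r$.

It remains to prove \eqref{eq:sep}. The condition $\|A_{\bb\ba}^Te-v\|\le r^{6/5}$ confines $\log\|A_{\bb\ba}\|$ to an interval of length $O(r^{1/10})$. Up to a constant independent of $\ba$, this logarithm equals
\[
Z_\ba=\log\|D_{f_\ba x_\bb}f_\bc\|+\log\|D_{x_\bb}f_\ba\|.
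\]
Put $h_\tau(x)=\|D_xf_\bc\|^{i\tau}$, so that $\|Dh_\tau\|_\infty\ll|\tau|$. Summing over all words $\ba\leadsto x_\bb$ of length $n$, we have
\[
\sum_\ba w_\ba(x_\bb)e^{i\tau Z_\ba}=\mathcal L_\tau^nh_\tau(x_\bb).
\]
We use \eqref{eq:gap} for large $|\tau|$ and the bound $\sum_\ba w_\ba(x_\bb)\ll1$ for the other $\tau$. By Esseen's concentration inequality, every interval $I$ of length $\eta\le1$ satisfies
\[
\sum_{\ba:\ Z_\ba\in I}w_\ba(x_\bb)\ll\eta\int_{|\tau|\le1/\eta}|\mathcal L_\tau^nh_\tau(x_\bb)|\,d\tau\ll\eta\,(1+\varrho^n\eta^{-2}).
\]
Taking $\eta=\max\{\varrho^{n/2},r^{1/10}\}$ gives \eqref{eq:sep}. Thus $\cF$ is admissible, and Theorem~\ref{thm:criterion} applies.\qed

\section{Patterson--Sullivan measures: Proof of Theorem~\ref{thm:PS}}\label{sec:PS}

\subsection{Preliminaries}
Let $\delta>0$ be the critical exponent of $\Gamma$. In this section $\mu$ is the measure on $\Lambda$ that satisfies $\gamma_*(|\gamma'|^\delta\mu)=\mu$ for all $\gamma\in\Gamma$, where $|\gamma'|$ is the Euclidean conformal factor. The Patterson--Sullivan measure based at any point is $\varphi_0\mu$ for some smooth compactly supported $\varphi_0\ge0$.

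Sullivan's shadow lemma \cite{Su} gives $\mu(B(x,r))\asymp r^\delta$ for $x\in\Lambda$ and $r\le1$. We also use \cite[Theorem 1.9]{BKS} in the following local form. There is $\kappa_1\in(0,1)$ such that
\begin{equation}\label{eq:PSdecay}
\Big|\int e^{i\lambda\Theta}u\,d\mu\Big|\ll_K|\lambda|^{-\kappa_1}
\end{equation}
whenever $\|u\|_{C^1}\le K$ and, on the $1/K$-neighborhood of $\supp u$, the phase satisfies $\|\nabla\Theta\|\ge1/K$ and has first and second derivatives bounded by $K$.

The theorem in \cite{BKS} assumes these bounds on all of $\Lambda$. To deduce \eqref{eq:PSdecay}, split $u$ into boundedly many pieces supported on small balls. On each ball, write $\Theta$ as an affine function plus a remainder, and cut off the remainder outside the doubled ball. The new phase has gradient bounded below near all of $\Lambda$.

By Esseen's inequality, \eqref{eq:PSdecay} implies
\begin{equation}\label{eq:sublevel}
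\int_{\{|\Theta|\le\eta\}}u\,d\mu\ll_K\eta^{\kappa_1}\qquad\text{for }u\ge0.
\end{equation}

\subsection{The family and its complexity}
For a M\"obius transformation $g$, put $\mu_g=g_*(|g'|^\delta\mu)$, viewed as a Radon measure on $\R^d$. Then $\mu_{g\gamma}=\mu_g$ for $\gamma\in\Gamma$. For $h_{y,r}(x)=(x-y)/r$ we have $\mu_{h_{y,r}g}=r^{-\delta}(h_{y,r})_*\mu_g$.

Let $o=(0,1)\in\mathbb H^{d+1}$. For a large constant $R_0$, let $\mathcal M$ be the set of $g$ such that $g^{-1}o$ is within $R_0$ of the convex hull of $\Lambda$. We take $R_0$ so large that $\mathcal M$ contains the identity. By convex cocompactness, $\mathcal M=\cK\Gamma$ for a compact set $\cK$.

Fix a smooth $\chi\ge0$ supported in $(-1,1)^d$ with $\sum_{n\in\Z^d}\chi(\cdot-n)=1$, and put
\[
\cF=\big\{(\varphi\circ O)\,\mu_g:\ \varphi\in\{\chi,\varphi_0\},\ O\in\mathrm O(d),\ g\in\cK\big\}.
\]
This family is $\mathrm O(d)$-invariant and contains $\varphi_0\mu$. Its members depend on $(O,g)$ in a Lipschitz way for the metric $d_1$, which proves (C). On any fixed ball, the measures $\mu_g$ with $g\in\cK$ are Ahlfors $\delta$-regular with uniform constants.

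\subsection{Flattening}
Let $\varphi\mu_g\in\cF$ and let $r$ be small. Let $Y_r$ be the set of $y\in r\Z^d$ with $\varphi\cdot(\chi\circ h_{y,r})\,\mu_g\ne0$. Regularity gives $\#Y_r\ll r^{-\delta}$.

For $y\in Y_r$, the set $g\Lambda$ contains a point within $\sqrt d\,r$ of $y$. It also contains a point at distance $\gg1$ from $y$, possibly $\infty$. The geodesic joining these two points passes within $O_d(1)$ of $(y,r)$. Hence $h_{y,r}g\in\mathcal M$, provided $R_0$ is large in terms of $d$, and $\nu_y:=\chi\mu_{h_{y,r}g}$ belongs to $\cF$. The partition of unity gives
\begin{equation}\label{eq:PSdec}
\varphi\mu_g=\varphi\cdot\sum_{y\in Y_r}r^\delta\,[y+r\nu_y].
\end{equation}
Replacing $\varphi$ by $\varphi(y)$ in each term costs $O(r)$ in total variation. This is the decomposition required in (F), with $\omega=\sum_y\varphi(y)r^\delta\delta_y$.

Let $\varphi_1\ge0$ be a fixed smooth cutoff equal to $1$ on a sufficiently large ball. By regularity, $\omega$ is obtained from a measure bounded by $C\varphi_1\mu_g$ by moving mass through distances $O(r)$. Apply \eqref{eq:PSdecay} with the phase $\Theta(x)=\langle e,gx\rangle$, where $e$ is a unit vector. It shows that $\varphi_1\mu_g$ has Fourier decay with exponent $\kappa_1$, uniformly for $g\in\cK$. So $J_m(\varphi_1\mu_g,T)\ll1$ once $2m\kappa_1>d$, and Lemma~\ref{lem:J} gives (F).

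\subsection{Separation}
Put $s=r^{1/20}$ and use \eqref{eq:PSdec} at scale $s$. For $y\in Y_s$ choose $\gamma_y\in\Gamma$ with $k_y:=h_{y,s}g\gamma_y\in\cK$, and put $G_y=g\gamma_y=h_{y,s}^{-1}k_y$. Then \eqref{eq:PSdec} becomes
\[
\varphi\mu_g=\sum_{y\in Y_s}s^\delta\,(G_y)_*(u_y\mu),\qquad u_y=(\varphi\circ G_y)\,(\chi\circ k_y)\,|k_y'|^\delta.
\]
Near $\Lambda$, the functions $u_y$ are uniformly bounded and uniformly Lipschitz. They vanish on a ball of radius $\gg1$ around the pole $\pi_y=G_y^{-1}\infty=k_y^{-1}\infty$. On their supports near $\Lambda$, we have $|G_y'|\asymp s$ and $\|D^2G_y\|\ll s$.

Next decompose $\mu$ itself at scale $r$, as $\mu=\sum_zr^\delta[z+r\nu_z]$. Here $z\in r\Z^d$ runs over $O(r^{-\delta})$ points within $O(r)$ of $\Lambda$, and $\nu_z=\chi\mu_{h_{z,r}}\in\cF$. On each piece, replace $u_y$ by $u_y(z)$ and $G_y$ by its affine approximation at $z$. We obtain a decomposition as in (S), with error $O(r)$ and
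\[
c_z=r^\delta,\qquad p_{zy}=s^\delta u_y(z),\qquad A_{zy}=r\,D_zG_y,\qquad\|A_{zy}\|\asymp rs=r^{21/20}.
\]
Terms with $u_y(z)=0$ are omitted. To prove \eqref{eq:sep}, we first show that the poles are spread out.

\begin{lem}\label{lem:poles}
Every pole $\pi_y$ is within $O(s)$ of $\Lambda$. For $s\le\eta\le1$, a ball of radius $\eta$ contains $\pi_y$ for $O((\eta/s)^\delta)$ values of $y$.
\end{lem}

\begin{proof}
We work in the ball model centered at $o$. The point $h_{y,s}o=(-y/s,1/s)$ is at distance $\asymp s$ from the boundary and within $O(s)$ of the boundary point $\infty$. The maps $k_y^{-1}$ are uniformly bi-Lipschitz on the closed ball. So
\[
w_y:=k_y^{-1}h_{y,s}o=\gamma_y^{-1}g^{-1}o
\]
is at distance $\asymp s$ from the boundary and within $O(s)$ of $\pi_y$. It also lies within $R_0$ of the convex hull, and hence within $O(s)$ of $\Lambda$. This proves the first assertion.

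If several poles lie in one ball of radius $s$, then the corresponding points $w_y$ lie in a hyperbolic ball of bounded radius. By discreteness, this leaves $O(1)$ choices for $\gamma_y$. Each choice arises from $O(1)$ values of $y$, because $g\gamma_yo$ is within bounded distance of $(y,s)$. By regularity, the part of the $O(s)$-neighborhood of $\Lambda$ in a ball of radius $\eta$ is covered by $O((\eta/s)^\delta)$ balls of radius $s$.
\end{proof}

The conformal factor $|G_y'(x)|$ is a constant multiple of $\|x-\pi_y\|^{-2}$. Fix $y,y'$ with $\Delta:=\|\pi_y-\pi_{y'}\|\ge s^{1/2}$, and put
\[
\Theta(x)=\frac1\Delta\log\frac{|G_y'(x)|}{|G_{y'}'(x)|},\qquad\text{so that}\qquad\|\nabla\Theta(x)\|=\frac{2}{\|x-\pi_y\|\,\|x-\pi_{y'}\|}.
\]
At points near $\Lambda$ and at distance $\gg1$ from both poles, this gradient is $\asymp1$ and the second derivatives are bounded.

Suppose that $A_{zy}^Te$ and $A_{zy'}^Te$ lie in one ball of radius $r^{6/5}$. Then the ratio of their norms is $1+O(s^3)$, so $|\Theta|\ll s^{5/2}$ on the ball of radius $O(r)$ around $z$. By regularity and \eqref{eq:sublevel}, the sum of $c_z$ over all such $z$ is $O(s^{\kappa_1})$. By Lemma~\ref{lem:poles}, there are $O(s^{-2\delta}s^{\delta/2})$ pairs $(y,y')$ with $\Delta<s^{1/2}$. Therefore
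\[
\sum_zc_z\Big(\sup_v\sum_{y:\ \|A_{zy}^Te-v\|\le r^{6/5}}p_{zy}\Big)^2\ll s^{\kappa_1}+s^{\delta/2}.
\]
The Cauchy--Schwarz inequality gives \eqref{eq:sep}. Thus $\cF$ is admissible, and Theorem~\ref{thm:criterion} applies.\qed

\section{Self-similar measures: Proof of Theorem~\ref{thm:selfsim}}\label{sec:selfsim}

Put $r_{\min}=\min_ar_a$ and $\cF=\{tO\mu:\ r_{\min}\le t\le1,\ O\in\mathrm O(d)\}$. Condition (C) is clear. Fix a member $\nu=tO\mu$.

The spectral gap forces the $O_a$ to act irreducibly. Since the $f_a$ have no common fixed point, they preserve no proper affine subspace. By the theorem of Banaji and Yu \cite{BY}, stated in \cite[Theorem 3.5]{BKS}, the conclusion of Khalil's theorem holds for $\mu$, and hence so does \eqref{eq:flat}. Iterate the self-similarity, stopping a word $\bb$ when first $tr_\bb\le r$. This gives
\[
\nu=\sum_\bb p_\bb\,[tOf_\bb(0)+r\nu_\bb],\qquad\nu_\bb=\frac{tr_\bb}{r}OO_\bb\mu\in\cF.
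\]
As in Section~\ref{sec:gibbs}, condition (F) follows from Lemma~\ref{lem:J}(2).

For (S), let $n$ be the largest integer with $r_{\min}^{n+1}\ge r^{1/10}$. Let $\ba$ run over the words of length $n$, and now stop $\bb$ when first $r_\bb\le r$. Then
\[
\nu=\sum_{\bb,\ba}p_\bb p_\ba\,[tOf_{\ba\bb}(0)+A_\ba\nu_\bb'],\qquad A_\ba=rtr_\ba OO_\ba,\qquad\nu_\bb'=\frac{r_\bb}{r}O_\bb\mu\in\cF,
\]
and $r^{11/10}\le\|A_\ba\|\le r$.

The condition $\|A_\ba^Te-v\|\le r^{6/5}$ confines $O_\ba^Te'$, where $e'=O^Te$, to a spherical cap $B$ of radius $\eta=2r^{1/10}$. Its total weight is therefore at most $P^n1_B(e')$. Rotations are isometries, so $P^n1_B(e')\le P^n1_{2B}(e'')$ for every $e''$ within $\eta$ of $e'$. Averaging over $e''$ and using the spectral gap, we get
\[
P^n1_B(e')\ll\eta^{d-1}+\varrho^n
\]
for some $\varrho<1$. Since $n\gg\log(1/r)$, this proves \eqref{eq:sep}, and Theorem~\ref{thm:criterion} applies.\qed

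\section{Proofs of the applications}\label{sec:appl}

\subsection{Proof of Corollary~\ref{cor:ergodic}}
The two quantitative bounds follow from Lemma~\ref{lem:PET}. They apply to $t\mapsto F(rt)$ with the same constants. By \cite[Theorem 1.1]{ZK}, the averages of $F$ along every F\o lner sequence in $\R^d$ converge in $L^2$ to one limit $F_\infty$. This applies to the dilates $rQ$ of any fixed cube $Q$. Approximating the density of $\mu*\psi_\rho$ by step functions, we find that $\int F(rt)\,d(\mu*\psi_\rho)(t)\to F_\infty$ for each fixed $\rho$. Hence
\[
\limsup_{r\to\infty}\Big\|\int F(rt)\,d\mu(t)-F_\infty\Big\|_{L^2}\le C\rho^\kappa,
\]
and we let $\rho\to0$.\qed

\subsection{Proof of Corollary~\ref{cor:szem}}
Choose cubes $Q_m$, with side lengths tending to infinity, in which $E$ has density at least $\alpha>0$. Identify opposite faces of $Q_m$ to get a torus $Y_m$ with normalized Haar measure, and let $E_m\subset Y_m$ be the image of $E\cap Q_m$. Put
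\[
c_m(t)=\operatorname{meas}\Big(E_m\cap\bigcap_j(E_m-P_j(t))\Big).
\]
By Lemma~\ref{lem:PET}, $c_m\in\cC_k$ for some $k$ independent of $m$.

We first bound the mean of $c_m$ from below. For $\tau\in\R^d$, expand $P_j(p\tau)=\sum_{i\ge1}p^iv_{ji}(\tau)$ in powers of $p\in\Z$. The translations by the vectors $v_{ji}(\tau)$ define an action of some $\Z^{M}$ on $Y_m$. The Bergelson--Leibman theorem \cite{BL} gives $N$ and $\eta>0$, independent of $m$ and $\tau$, such that
\[
\max_{1\le p\le N}c_m(p\tau)\ge\eta.
\]
The uniformity follows from the weak-$*$ compactness of the set of invariant measures on $\{0,1\}^{\Z^{M}}$. Averaging over $\tau\in[0,R/N]^d$ shows that the mean of $c_m$ over $[0,R]^d$ is at least $\eta'=\eta N^{-d-1}$, for all $R$ and $m$.

Next put $\bar c_m(u)=\int_{[0,1]^d}c_m(u+\tau)\,d\tau$ for $u\in\Z^d$. Expand $P_j(u+\tau)=\sum_\gamma u^\gamma v_{j\gamma}(\tau)$ in monomials in $u$. The maps $(x,\tau)\mapsto(x+v_{j\gamma}(\tau),\tau)$ commute and preserve the measure on $Y_m\times[0,1]^d$. So $\bar c_m$ is a polynomial correlation sequence of an action of some $\Z^{M'}$, with polynomials that do not depend on $m$. By the same compactness, a subsequence of $(\bar c_m)$ converges pointwise to another such correlation sequence $\bar c$. By \cite[Theorem 1.1]{ZK}, $\bar c$ has the same mean $L$ along every F\o lner sequence. The previous paragraph gives $L\ge\eta'$.

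Choose $\rho$ with $\|\mu-\mu*\psi_\rho\|_{(k)}\le\eta'/4$, and let $W$ be the density of $\mu*\psi_\rho$. Uniformly in $m$,
\[
\int c_m(rt)W(t)\,dt=r^{-d}\sum_{u\in\Z^d}\bar c_m(u)W(u/r)+o(1)\qquad\text{as }r\to\infty.
\]
With $\bar c$ in place of $\bar c_m$, the main term tends to $L$. So for every large $r$, and all $m$ in the subsequence that are large in terms of $r$, we have $\int c_m(rt)\,d\mu(t)\ge\eta'/2$.

Fourier decay implies that $\mu$ has no atoms. Hence $c_m(rt)\ge\eta'/2$ for some nonzero $t\in\supp\mu$. For fixed $r$, the proportion of $x\in Q_m$ whose pattern crosses the boundary of $Q_m$ tends to $0$ as $m\to\infty$. So for large $m$ one of these patterns lies in $E$.\qed

\subsection{Proof of Corollary~\ref{cor:primes}}
Put $\lambda(n)=\log n$ if $n$ is prime and $\lambda(n)=0$ otherwise, and let
\[
S(h)=\sum_{N<n\le2N}\prod_{j=0}^{k-1}\lambda(n+jh).
\]
We use a special case of the theorem of Matom\"aki, Shao, Tao and Ter\"av\"ainen on linear equations in primes in short intervals \cite[Theorem 1.7]{MSTT}, which allows intervals of length $N^{5/8+\e}$. There is $\mathfrak S>0$ such that
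\begin{equation}\label{eq:MSTT}
\sum_{h\in I}S(h)=(\mathfrak S+o(1))\,N|I|
\end{equation}
uniformly over intervals $I$ of length $N^{7/10}$ whose elements are $\asymp N$.

Let $M=CN$ for a large integer $C$. On the circle $\R/M\Z$, put $f(x)=\lambda(n)/\log M$ if $|x-n|\le1/10$ with $1\le n\le M$, and $f(x)=0$ elsewhere. Let $f_0$ be the part of $f$ with $N<n\le2N$. By Lemma~\ref{lem:PET}, the function
\[
c(t)=\frac1M\int_{\R/M\Z}f_0(x)\prod_{j=1}^{k-1}f(x+jNt)\,dx
\]
belongs to $\cC_{k-1}$.

For $t$ near $\supp\mu$ there is no wrapping around the circle. If every $x+jNt$ is within $1/10$ of an integer $n_j$, then the second differences of $(n_j)$ vanish, so the $n_j$ form a progression. Hence, for such $t$,
\[
c(t)=\frac1{M(\log M)^k}\sum_hS(h)\,w(Nt-h),
\]
where $w(y)$ is the length of the set $\{z:|z+jy|\le1/10\text{ for }0\le j<k\}$. The function $w$ is bounded, is supported in $[-1/5,1/5]$, and has positive integral.

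Take $\rho=N^{-1/10}$. The density of $\mu*\psi_\rho$ has Lipschitz constant $O(\rho^{-2})$, so it varies by $O(N^{-1/10})$ on intervals of length $N^{-3/10}$. Thus \eqref{eq:MSTT} evaluates $\int c\,d(\mu*\psi_\rho)$. Replacing $\mu*\psi_\rho$ by $\mu$ changes the integral by a negative power of $N$, which absorbs the factor $(\log M)^k$. We obtain
\[
\int\sum_hS(h)\,w(Nt-h)\,d\mu(t)=\Big(\mathfrak S\int w+o(1)\Big)N.
\]
So $S(h)\gg N$ for some $h$ within $1/5$ of $N\cdot\supp\mu$, and the corollary follows.\qed

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures}, preprint, 2023.

\bibitem{BKS} S. Baker, O. Khalil and T. Sahlsten, \emph{Fourier decay from $L^2$-flattening}, arXiv preprint, 2024.

\bibitem{BS} S. Baker and T. Sahlsten, \emph{Spectral gaps and Fourier dimension for self-conformal sets with overlaps}, preprint, 2023.

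\bibitem{BY} A. Banaji and H. Yu, \emph{Fourier transform of nonlinear images of self-similar measures: quantitative aspects}, preprint, 2025.

\bibitem{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).

\bibitem{Be} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Bj} M. Bj\"orklund, \emph{Ergodic theorems for homogeneous dilations}, in Random Walks, Boundaries and Spectra, Birkh\"auser, 2011.

\bibitem{Bo} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986).

\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).

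\bibitem{BFLMR} A. Burgin, A. Fragkos, M. T. Lacey, D. Mena and M. C. Reguera, \emph{Szemer\'edi's theorem along Cantor sets of integers}, arXiv:2602.15299.

\bibitem{Ca} M. Carnovale, \emph{Higher-order Fourier dimension and frequency decompositions}, arXiv:1308.2918.

\bibitem{CMP} B. Cook, \'A. Magyar and M. Pramanik, \emph{A Roth type theorem for dense subsets of $\R^d$}, arXiv:1511.06010.

\bibitem{DKR} P. Durcik, V. Kova\v c and L. Rimani\'c, \emph{On side lengths of corners in positive density subsets of the Euclidean space}, arXiv:1609.09056.

\bibitem{Kh} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv preprint, 2023.

\bibitem{LNP} J. Li, F. Naud and W. Pan, \emph{Kleinian Schottky groups, Patterson--Sullivan measures, and Fourier decay}, Duke Math. J. 170 (2021).

\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals I. All intervals}, Forum Math. Pi 11 (2023).

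\bibitem{SS} T. Sahlsten and C. Stevens, \emph{Fourier transform and expanding maps on Cantor sets}, Amer. J. Math. 146 (2024).

\bibitem{Su} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem{Vi} E. Viola, \emph{The sum of $d$ small-bias generators fools polynomials of degree $d$}, Comput. Complexity 18 (2009).

\bibitem{Wa} M. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).

\bibitem{ZK} P. Zorin-Kranich, \emph{Norm convergence of multiple ergodic averages on amenable groups}, arXiv:1111.7292.

\end{thebibliography}

\end{document}
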